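\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\chr}{\mathrm{char}\,}
\newcommand{\gen}{\mathbf{gen}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fm}{\mathfrak m}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The genus over a finitely generated field]{The genus of a division algebra over a finitely generated field}
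\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an infinite finitely generated field that is not a global field, and let $D$ be a central division $K$-algebra of degree prime to the characteristic. We prove that a Brauer class split by all maximal subfields of $D$ is a multiple of $[D]$. Hence the genus of $D$ is exactly the set of generators of the cyclic group $\langle [D]\rangle$. It follows that over every finitely generated field of characteristic $\neq 2$, a division algebra of exponent two, and in particular a quaternion division algebra, is determined by its maximal subfields. We also compute the genus of the algebraic groups $\mathrm{SL}_{1,A}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $D$ be a central division algebra of degree $n$ over a field $K$, with class $[D]\in\Br(K)$. The \emph{genus} $\gen(D)$ is the set of classes of those central division $K$-algebras of degree $n$ that contain the same degree $n$ extensions of $K$ as $D$. Chernousov, Rapinchuk and Rapinchuk \cite[Theorem 2.2]{CRR13} proved that
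\begin{equation}\label{E:CRR}
|\gen(D)|\leqslant |{}_n\Br(K)_V|\cdot\varphi(n)^r .
\end{equation}
Here $V$ is a suitable set of discrete valuations with residue characteristics prime to $n$, the group ${}_n\Br(K)_V$ consists of the $n$-torsion classes unramified at $V$, and $r$ is the number of places of $V$ where $D$ ramifies. The main application is to finitely generated fields, over which the genus is now known to be always finite \cite{CRR16}, \cite{CRR20}. In the other direction, all generators of $\langle[D]\rangle$ have the same splitting fields, so they lie in $\gen(D)$. Over a global field, the genus consists of the classes with the same local indices as $D$, and it can be much larger than this set of generators.

Over other finitely generated fields, the genus has been computed only in special cases. It is trivial for algebras of exponent two over purely transcendental extensions of global fields of characteristic $\neq 2$ (\cite{RR10}, \cite[Corollary 3.8]{CRR13}; see also \cite{GS}, \cite{KM}). It shrinks to the set of generators if one extends scalars from $K$ to $K(x_1,\dots,x_{n-1})$ \cite[Theorems 1.5 and 8.1]{CRR24}. For a tame quaternion algebra over the function field of a curve with a rational point over a global field, Srimathy \cite{Sri} bounded its size by that of the $2$-torsion in the Tate--Shafarevich group of the Jacobian. The question of whether a quaternion algebra over a finitely generated field of characteristic $\neq2$ can have nontrivial genus \cite[Question 8.8]{RR20} has remained open (cf.\ \cite{Tikh}).

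The goal of this paper is to determine the genus over all finitely generated fields, keeping the assumption of \cite{CRR13} that $n$ is prime to the characteristic. Amitsur's theorem \cite{Ami} says that a Brauer class split by \emph{all} splitting fields of a central simple algebra $A$ is a multiple of $[A]$. Its proof uses transcendental extensions. We show that maximal subfields suffice. If $A$ has degree $n$, we call a subfield $L\subset A$ a \emph{generic maximal subfield} if $L/K$ is separable of degree $n$ and its Galois closure has group $S_n$.

\medskip

\noindent{\bf Theorem \ref{T:Main}.} {\it Let $K$ be an infinite finitely generated field that is not a global field, and let $A$ be a central simple $K$-algebra of degree prime to $\chr K$. If $\beta\in\Br(K)$ is split by every generic maximal subfield of $A$, then $\beta\in\langle[A]\rangle$.}

\medskip

So for these fields (\ref{E:CRR}) is replaced by an equality in which neither the unramified Brauer group nor the ramification of $D$ appears.

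\medskip

\noindent{\bf Theorem \ref{T:Genus}.} {\it Let $K$ be as in Theorem \ref{T:Main}, and let $D$ be a central division $K$-algebra of exponent $e$ prime to $\chr K$. Then
$$\gen(D)=\{\,m[D] \mid \gcd(m,e)=1\,\},\quad\text{and so}\quad |\gen(D)|=\varphi(e).$$}

\noindent{\bf Corollary \ref{C:Two}.} {\it Over any finitely generated field of characteristic $\neq2$, every central division algebra $D$ of exponent $2$ satisfies $|\gen(D)|=1$.}

\medskip

This answers the question above in the negative. Finite generation cannot be dropped, as there are quaternion algebras of nontrivial and even infinite genus over larger fields \cite{GS}, \cite{Meyer}. We do not treat degrees divisible by the characteristic (see Remark \ref{R:p}).

The difficulty is that two distinct Brauer classes may agree over all the completions of $K$ at divisorial valuations, so a global argument is needed. In \S\ref{S:Curves} we construct maximal subfields with prescribed behavior along a nodal curve on a model of $K$, and deduce a reciprocity law for $\beta$ on that curve. This is an analogue, along a curve, of the selectivity of orders found by Chevalley \cite{Chev} and Chinburg--Friedman \cite{CF}. The characters to which the law is applied are built in \S\ref{S:Char}, by a pigeonhole argument of the kind used to realize solvable groups as Galois groups (cf.\ \cite{Neu}, \cite[Ch.\ IX]{NSW}). In \S\ref{S:Genus} we let the curve vary in a family and prove the main results. The passage from curves to the whole model is in the spirit of Wiesend's class field theory (cf.\ \cite{KS}). Finally, \S\ref{S:Gen} treats the groups $\mathrm{SL}_{1,A}$.

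\section{Maximal subfields and a reciprocity law on curves}\label{S:Curves}

Fix an integer $n\geqslant2$, invertible on all schemes below. Cohomology is \'etale, and $H^i(Y)$ means $H^i(Y,\mu_n)$. For a closed subscheme $Z\subset Y$ with open complement $j$, we put $H^i(Y,Z)=H^i(Y,j_!\mu_n)$. We write $c\colon\Pic(Y)\to H^2(Y)$ for the Kummer boundary map and $\kappa(s)$ for the residue field of a point $s$. A \emph{character} of a global field is a continuous homomorphism $\chi$ from its idele class group to $\Z/n\Z$, and $\chi_w$ is its component at a place $w$.

In this section, $R$ is a regular domain of dimension $\geqslant2$, finitely generated over $\Z$, with $\Pic(R)=0$. Put $\cX=\Spec R$, and let $K$ be the field of fractions of $R$. Let $\cA$ be an Azumaya $R$-algebra of degree $n$, and let $\alpha\in H^2(\cX)$ be the obstruction to lifting its class from $H^1(\cX,\mathrm{PGL}_n)$ to $H^1(\cX,\mathrm{SL}_n)$. We fix $\beta\in H^2(\cX)$ such that

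\medskip

\noindent $(*)$\quad {\it $\beta$ vanishes over every generic maximal subfield of $A=\cA\otimes_RK$.}

\medskip

\noindent These assumptions are inherited by dense affine open subschemes of $\cX$.

Let $W_1,W_2\subset\cX$ be regular closed subschemes of pure dimension one. Suppose that the scheme $Z=W_1\cap W_2$ is finite and reduced, that it meets every connected component of $W_1$ and of $W_2$, and that $\kappa(s)$ contains a primitive $n$th root of unity for all $s\in Z$. Put $W=W_1\cup W_2$, and let $\partial_W$ be the composition
$$\cO(Z)^\times\longrightarrow H^1(Z)\longrightarrow H^2(W_2,Z)=H^2(W,W_1)\longrightarrow H^2(W).$$

Consider a family $\rho=(\rho_s)_{s\in Z}$ of homomorphisms $\rho_s\colon\kappa(s)^\times\to\Z/n\Z$, each of which is zero or surjective. We call $\rho$ \emph{admissible for $W_i$} if the function field of each connected component $V$ of $W_i$ has a character $\chi$ such that

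\begin{itemize}
\item[(A1)] $\chi_w=0$ at all places $w$, archimedean or not, that are not closed points of $V$;
\item[(A2)] $\chi_w$ is unramified at all closed points $w$ of $V\setminus Z$;
\item[(A3)] for $s\in V\cap Z$, the restriction of $\chi_s$ to the units is induced by $\rho_s$, and $\chi_s=0$ if $\rho_s=0$.
\end{itemize}

The main result of this section is the following.

\begin{prop}\label{P:Rec}
Assume that $\alpha|_W=0$ and $\beta|_W=\partial_W(g)$ with $g\in\cO(Z)^\times$. If $\rho$ is admissible for both $W_1$ and $W_2$, then $\sum_{s\in Z}\rho_s(g(s))=0$.
\end{prop}

The proof rests on the next lemma, which is the only place where $(*)$ is used.

\begin{lemma}\label{L:Lift}
Let $W\subset\cX$ be any reduced closed subscheme of pure dimension one with $\alpha|_W=0$. Let $f\in\cO(W)[\lambda]$ be monic of degree $n$ and separable at the generic points of $W$, and put $W'=\Spec\cO(W)[\lambda]/(f)$. Assume that each singular point $s$ of $W$ lies on an irreducible component $V$ for which $\cO_{V,s}$ and $\cO_{V,s}[\lambda]/(f)$ are regular. Then

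\smallskip

\noindent{\rm(i)} the image of $\beta$ in $H^2(W',\Gm)$ is zero;

\noindent{\rm(ii)} every line bundle $N$ on $W$ with $c(N)=\beta|_W$ is the norm of a line bundle on $W'$.
\end{lemma}

\begin{proof}
Let $I\subset R$ be the ideal of $W$. For a closed point $y$ of $W'$, let $\fm_y\subset R[\lambda]$ be the corresponding maximal ideal. We first find a monic lift $f_1\in R[\lambda]$ of $f$ such that
\begin{equation}\label{E:reg}
f_1\notin\fm_y^2\quad\text{for all closed points } y\in W'.
\end{equation}
Start with any monic lift $f_0$. The condition holds at $y$, for every lift, if $W'\to W$ is \'etale at $y$. By our assumption, the same is true if $y$ lies over a singular point of $W$. Only finitely many points $y_1,\dots,y_m$ remain. At the point below $y_i$, the scheme $W$ is regular of dimension one and $\cX$ has dimension $\geqslant2$. So some $t_i\in I$ is a regular parameter there, and then $t_i\notin\fm_{y_i}^2$. Choose $q_i\in R[\lambda]$ congruent to $1$ modulo $\fm_{y_i}$ and to $0$ modulo $\fm_{y_j}$ for $j\ne i$. Taking remainders modulo $f_0$, we may assume that $\deg q_i<n$. Then $f_1=f_0+\sum t_iq_i$ satisfies (\ref{E:reg}), where the sum is over those $i$ with $f_0\in\fm_{y_i}^2$.

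Next we construct a maximal subfield. As $\alpha|_W=0$, the algebra $\cA/I\cA$ is the endomorphism algebra of a projective module with trivial determinant. Such a module is free because $\dim W=1$. So $\cA/I\cA\simeq M_n(\cO(W))$, and we let $x_0$ be the companion matrix of $f$. The characteristic polynomial map is smooth at companion matrices, since they form a section of it. Hence $x_0$ lifts to an element $x_1\in\cA/I^2\cA$ with reduced characteristic polynomial $f_1\bmod I^2$.

For each partition of $n$, pick a closed point of $\cX\setminus W$ and a separable monic polynomial over its residue field whose factorization has that type. We take these points distinct. At each of them $\cA$ is a matrix algebra. By the Chinese remainder theorem, $x_1$ lifts to some $x\in\cA$ whose reduced characteristic polynomial $f_2$ reduces to all the chosen polynomials. The Galois group of $f_2$ over $K$ meets every conjugacy class of $S_n$, and so equals $S_n$. Thus $L=K[x]$ is a generic maximal subfield of $A$.

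The scheme $Y=\Spec R[\lambda]/(f_2)$ is integral with function field $L$. The map $\pi\colon Y\to\cX$ is finite and flat, with $\pi^{-1}(W)=W'$. Since $f_2\equiv f_1\bmod I^2$, condition (\ref{E:reg}) shows that $Y$ is regular along $W'$. Choose an open $U\supset W$ such that $Y_U=\pi^{-1}(U)$ is regular. Then $H^2(Y_U,\Gm)$ injects into $\Br(L)$ (see \cite[\S3.5]{CTS}), so $\beta$ vanishes in $H^2(Y_U,\Gm)$ by $(*)$.

Let $\mathcal T$ be the kernel of the norm map $\pi_*\Gm\to\Gm$. The Kummer sequence maps to the exact sequence $1\to\mathcal T\to\pi_*\Gm\to\Gm\to1$, by the identity on the last term. We get an exact sequence
$$\Pic(Y_U)\xrightarrow{\ \mathrm{norm}\ }\Pic(U)\longrightarrow H^2(U,\mathcal T)\longrightarrow H^2(Y_U,\Gm),$$
whose middle arrow is $c$ followed by $H^2(U)\to H^2(U,\mathcal T)$. As $\Pic(U)=0$, the image of $\beta$ in $H^2(U,\mathcal T)$ is zero. The same construction applies to $W'\to W$, compatibly with restriction from $U$. The resulting exact sequence for $W$ gives both assertions.
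\end{proof}

\noindent{\it Proof of Proposition \ref{P:Rec}.} Let $V$ be a component of $W_1$ or $W_2$, with function field $F$ and character $\chi$. By class field theory, $\chi$ defines a Galois $F$-algebra $F'$ with group $\Z/n\Z$. Let $\cO'$ be the integral closure of $\cO(V)$ in $F'$. By (A3), at $s\in V\cap Z$ the algebra $F'$ is totally ramified if $\rho_s\neq0$ and totally split if $\rho_s=0$. Therefore
$$\cO'\otimes\kappa(s)\simeq\kappa(s)[\lambda]/(f_s),\qquad f_s=\begin{cases}\lambda^n&\text{if }\rho_s\neq0,\\ \lambda^n-1&\text{if }\rho_s=0.\end{cases}$$
Choose $\theta\in\cO'$ that maps to $\lambda$ for every $s\in V\cap Z$, and let $f_V$ be its characteristic polynomial. By Nakayama's lemma, $\cO_{V,s}[\lambda]/(f_V)=\cO'\otimes\cO_{V,s}$ for these $s$. In particular, this ring is regular and $F[\lambda]/(f_V)=F'$. Since $f_s$ depends only on $\rho_s$ and $\cO(W)=\cO(W_1)\times_{\cO(Z)}\cO(W_2)$, the polynomials $f_V$ glue to a polynomial $f$ as in Lemma \ref{L:Lift}.

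Consider the invertible $\cO(W)$-module
$$N=\{(a_1,a_2)\in\cO(W_1)\times\cO(W_2)\mid a_1|_Z=g\cdot a_2|_Z\}.$$
The Kummer and Mayer--Vietoris boundary maps commute up to sign, so $c(N)=\pm\partial_W(g)$. By Lemma \ref{L:Lift}(ii), $N$ is the norm of a line bundle $N'$ on $W'$. Take a section of $N'$ that generates it at all points over $Z$, and let $(a_1,a_2)\in N$ be its norm. Then $a_1$ and $a_2$ are units along $Z$.

Let $V$ be a component of $W_i$ and $w\in V$ a closed point. Since $N'$ is trivial over the semilocal ring $\cO_{V,w}[\lambda]/(f_V)$, we have $a_i|_V\in\cO_{V,w}^\times\cdot N_{F'/F}(F'^\times)$. Together with (A1) and (A2), this gives $\chi_w(a_i)=0$ at every place $w$ outside $Z$. As $\chi$ kills $F^\times$, summing over the components of $W_i$ yields $\sum_{s\in Z}\rho_s(a_i(s))=0$. Subtracting these relations for $i=1,2$ proves the proposition. \hfill$\Box$

\section{Characters with prescribed local behavior}\label{S:Char}

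Let $k$ be a global field of characteristic prime to $n$, and let $F/k$ be a separable field extension of degree $d\geqslant5$. Let $\Omega/k$ be a finite Galois extension that contains $\mu_n$, contains $\sqrt{-1}$ if $n$ is even, and admits $d$ distinct $k$-embeddings $\iota_1,\dots,\iota_d\colon F\to\Omega$. For $\sigma\in\Gal(\Omega/k)$, write $\sigma\iota_j=\iota_{\sigma(j)}$. We assume that \emph{$\Gal(\Omega/k(\mu_n))$ is $3$-transitive on $\{1,\dots,d\}$.} Let $S$ be a nonempty finite set of places of $k$ containing those that are archimedean, divide $n$, or ramify in $\Omega$. We take $S$ so large that the rings of $S$-integers $\cO_{k,S}$ and $\cO_{F,S}$ are principal.

A prime $\fP$ of $\Omega$ is \emph{split} if the place of $k$ below it is outside $S$ and splits completely in $\Omega$. The primes of $F$ over this place are then $w_j(\fP)=\iota_j^{-1}(\fP)$ for $1\leqslant j\leqslant d$. Identify $\mu_n(\Omega)$ with $\Z/n\Z$, and write $(x|\fP)\in\Z/n\Z$ for the $n$th power residue symbol. If a character $\chi$ is unramified at $w$, then $\chi(w)$ denotes its value on a uniformizer. We normalize class field theory so that the Kummer character of $a\in\Omega^\times$ has value $(a|\fP)$ at $\fP$ when $a$ is a unit there. For arbitrary $a$, its restriction to the units at $\fP$ is then the tame symbol
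\begin{equation}\label{E:tame}
x\longmapsto-\mathrm{ord}_\fP(a)\cdot(x|\fP).
\end{equation}

\begin{prop}\label{P:Char}
Let $y\in\Omega^\times$ be an $S$-unit that is not congruent modulo $\Omega^{\times n}$ to any $\iota_1(u)/\iota_2(u)$ with $u\in\cO_{F,S}^\times$. Then there are split primes $\fP_1,\dots,\fP_{n+1}$ over distinct places of $k$ and a character $\chi$ of $F$ such that

\smallskip

\noindent{\rm(a)} $\chi_w=0$ if $w$ lies over $S$, or if $w=w_j(\fP_i)$ with $j\geqslant3$;

\noindent{\rm(b)} $\chi$ is given by $u\mapsto(\iota_1(u)|\fP_i)$ on the units at $w_1(\fP_i)$ and by $u\mapsto-(\iota_2(u)|\fP_i)$ on the units at $w_2(\fP_i)$, and is unramified elsewhere;

\noindent{\rm(c)} $\sum_i(y|\fP_i)\neq0$.
\end{prop}

We begin with some notation. Let $\Omega'/\Omega$ be generated by the $n$th roots of $y$ and of all $\iota_1(u)/\iota_2(u)$ with $u\in\cO_{F,S}^\times$. This is a finite abelian extension, unramified outside $S$. By Kummer theory, some $\phi\in\Gal(\Omega'/\Omega)$ fixes the latter roots and moves $\sqrt[n]{y}$. Call a split prime \emph{suitable} if its Frobenius in $\Omega'/\Omega$ is $\phi$. Split primes have Dirichlet density one in $\Omega$, so there are infinitely many suitable primes. The symbol $(y|\fP)$ has the same nonzero value for all of them.

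Since $\cO_{F,S}$ is principal, the idele class group of $F$ modulo the components over $S$ is $(\prod_{w\nmid S}\cO_w^\times)/\cO_{F,S}^\times$. So for a suitable $\fP$, the formula
$$(u_w)_w\longmapsto\big(\iota_1(u_{w_1(\fP)})\,\big|\,\fP\big)-\big(\iota_2(u_{w_2(\fP)})\,\big|\,\fP\big)$$
defines a character $\chi_\fP$ of $F$ that vanishes over $S$. Let $\Lambda$ be the free $\Z/n\Z$-module with basis $\varepsilon_3,\dots,\varepsilon_d$. Let $\Lambda_0\subset\Lambda$ consist of the vectors whose coordinate sum lies in $2(\Z/n\Z)$, and put $\Delta=\{(a,b)\in\Lambda^2\mid a+b\in\Lambda_0\}$. For suitable primes $\fP,\fQ$ that are either equal or lie over distinct places, set
$$\ell(\fP,\fQ)=\sum_{j\geqslant3}\chi_\fP(w_j(\fQ))\,\varepsilon_j\in\Lambda .$$

\begin{lemma}\label{L:Parity}
We have $\ell(\fP,\fP)\in\Lambda_0$ and $(\ell(\fP,\fQ),\ell(\fQ,\fP))\in\Delta$.
\end{lemma}

\begin{proof}
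We may assume that $n$ is even. It is enough to show that $\sum_{\fP,\fQ\in\Sigma}\ell(\fP,\fQ)\in\Lambda_0$ for any finite set $\Sigma$ of suitable primes over distinct places. The reduction of $\chi=\sum_{\fP\in\Sigma}\chi_\fP$ modulo $2$ is the quadratic character of some $z\in F^\times$. This element is a local square over $S$, and has odd valuation exactly at the primes $w_1(\fP),w_2(\fP)$ with $\fP\in\Sigma$. So $k(\sqrt{N_{F/k}(z)})/k$ is everywhere unramified and split at $S$. As $\cO_{k,S}$ is principal, $N_{F/k}(z)$ is a square.

We compare the Hasse invariants of the quadratic forms $\mathrm{Tr}_{F/k}(zx^2)$ and $\mathrm{Tr}_{F/k}(x^2)$. At the places in $S$, the forms are isometric. At the places outside $S$ and not below $\Sigma$, both admit unimodular lattices and the residue characteristic is odd, so both invariants are trivial. At the place below $\fQ\in\Sigma$, the forms are $\langle z_1,\dots,z_d\rangle$ and $\langle1,\dots,1\rangle$, where $z_j=\iota_j(z)\in\Omega_\fQ$. Put $z'=z_3\cdots z_d$. Only $z_1$ and $z_2$ have odd valuation, and both $z_1z_2z'$ and $-1$ are squares. So, in terms of quadratic Hilbert symbols,
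$$\prod_{i<j}(z_i,z_j)=(z_1,z_2)=(z_1,z_1z')=(z_1,z').$$
This is $-1$ exactly when $z'$ is a nonsquare, that is, when $\sum_{j\geqslant3}\chi(w_j(\fQ))$ is odd. By Hilbert reciprocity, this happens for an even number of $\fQ\in\Sigma$, as required.
\end{proof}

\begin{lemma}\label{L:Free}
Let $\Sigma$ be a finite set of suitable primes over distinct places, and let $\delta_\fP\in\Delta$ be given for each $\fP\in\Sigma$. Then there is a suitable prime $\fQ$ over a new place such that $(\ell(\fP,\fQ),\ell(\fQ,\fP))=\delta_\fP$ for all $\fP\in\Sigma$.
\end{lemma}

\begin{proof}
Fix $\fP\in\Sigma$, and let $\varpi_j\in\cO_{F,S}$ generate $w_j(\fP)$. Let $N_j$ be the norm map from the ideles of $\Omega$ to those of $F$ defined by $\iota_j$. For a suitable $\fQ$ over a new place and $j\geqslant3$, we have
$$\chi_\fP(w_j(\fQ))=(\chi_\fP\circ N_j)(\fQ),\qquad \chi_\fQ(w_j(\fP))=\big(\iota_2(\varpi_j)/\iota_1(\varpi_j)\,\big|\,\fQ\big).$$
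The second equality holds because $\chi_\fQ$ kills the principal idele $\varpi_j$. The characters $\chi_\fP\circ N_j$ and the Kummer characters of $\iota_2(\varpi_j)/\iota_1(\varpi_j)$ together form a homomorphism $\Phi_\fP\colon\Gal(\Omega^{\mathrm{ab}}/\Omega)\to\Lambda^2$. It is unramified outside $S$ and the conjugates of $\fP$, and
$$(\ell(\fP,\fQ),\ell(\fQ,\fP))=\Phi_\fP(\mathrm{Frob}_\fQ).$$

We claim that the images under $\Phi_\fP$ of the inertia groups at the conjugates of $\fP$ generate a subgroup containing $\Delta$. Let $x$ be a unit at $\fP$ with $(x|\fP)=1$, and let $\sigma\in\Gal(\Omega/k(\mu_n))$. Then $(\sigma x|\sigma\fP)=1$ and $\iota_j^{-1}(\sigma\fP)=w_{\sigma^{-1}(j)}(\fP)$. Put $\varepsilon_1=\varepsilon_2=0$. By the definition of $\chi_\fP$ and by (\ref{E:tame}), the unit $\sigma x$ at $\sigma\fP$ is sent by $\Phi_\fP$ to
$$\big(\varepsilon_{\sigma(1)}-\varepsilon_{\sigma(2)},\ \varepsilon_{\sigma^{-1}(1)}-\varepsilon_{\sigma^{-1}(2)}\big).$$
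Let $j,l\geqslant3$ be distinct. By $3$-transitivity, we may take $\sigma$ sending $(l,1,2)$ to $(1,j,2)$, which gives $(\varepsilon_j,\varepsilon_l)$. We may also take $\sigma$ sending $(1,j,2)$ to $(j,2,1)$, which gives $(\varepsilon_j,-\varepsilon_j)$. Since $d\geqslant5$, differences of elements of the first kind generate all pairs whose two coordinate sums are zero. The pairs of coordinate sums of our elements are $(1,1)$ and $(1,-1)$. These generate $\{(a,b)\mid a+b\in2(\Z/n\Z)\}$, and the claim follows.

Now take any suitable $\fQ_0$ over a new place. By Lemma \ref{L:Parity}, $\Phi_\fP(\mathrm{Frob}_{\fQ_0})\in\Delta$ for all $\fP\in\Sigma$. The inertia groups at the conjugates of $\fP$ act trivially on $\Omega'$ and are killed by $\Phi_{\fP'}$ for $\fP'\in\Sigma\setminus\{\fP\}$. So, multiplying $\mathrm{Frob}_{\fQ_0}$ by elements of these groups, we obtain an automorphism that induces $\phi$ on $\Omega'$ and has image $\delta_\fP$ under each $\Phi_\fP$. Chebotarev's theorem provides $\fQ$.
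\end{proof}

\noindent{\it Proof of Proposition \ref{P:Char}.} We choose suitable primes over distinct places one at a time, and sort them into lists indexed by $b\in\Lambda_0$. A prime $\fP$ is appended to the list with index $\ell(\fP,\fP)$. Suppose that every list has length $\leqslant n$. Since $\Lambda_0^2\subset\Delta$, Lemma \ref{L:Free} lets us choose the next prime $\fQ$ so that, for every nonempty list $\fP_1,\dots,\fP_m$ with index $b$,
$$\ell(\fP_m,\fQ)=-b,\qquad \ell(\fQ,\fP_1)=-b\ \text{ if } m=n,$$
and all other $\ell(\fP_i,\fQ)$ and $\ell(\fQ,\fP_i)$ vanish.

As $\Lambda_0$ is finite, some list eventually reaches length $n+1$. Call it $\fP_1,\dots,\fP_{n+1}$, and let $b$ be its index. Then $\ell(\fP_h,\fP_i)$ equals $b$ if $h=i$, equals $-b$ if $h\equiv i-1\pmod{n+1}$, and is zero otherwise. So $\sum_h\ell(\fP_h,\fP_i)=0$ for every $i$, and $\chi=\sum_h\chi_{\fP_h}$ satisfies (a) and (b). Finally, $\sum_i(y|\fP_i)=(n+1)(y|\fP_1)=(y|\fP_1)\neq0$. \hfill$\Box$

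\section{The genus over finitely generated fields}\label{S:Genus}

We will now combine the results of \S\S\ref{S:Curves}--\ref{S:Char} to prove the following.

\begin{thm}\label{T:Main}
Let $K$ be an infinite finitely generated field that is not a global field, and let $A$ be a central simple $K$-algebra of degree prime to $\chr K$. If $\beta\in\Br(K)$ is split by every generic maximal subfield of $A$, then $\beta\in\langle[A]\rangle$.
\end{thm}

Let $n$ be the degree of $A$; we may assume that $n\geqslant2$. Generic maximal subfields exist, by the choice of factorization types made in the proof of Lemma \ref{L:Lift}. So $n\beta=0$. We first view $K$ as the function field of a curve.

\begin{lemma}\label{L:Fib}
There are a global field $k$ and a purely transcendental extension $k_1/k$, possibly trivial, such that $K$ is a regular extension of $k_1$ of transcendence degree one.
\end{lemma}

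\begin{proof}
Let $k_0$ be the algebraic closure of the prime field in $K$. Then $K$ is the function field of a smooth $k_0$-variety of dimension $m$, where $m\geqslant1$ in characteristic zero and $m\geqslant2$ otherwise. Take local parameters $u_1,\dots,u_m$ at a closed point $s$, and put $k_1=k_0(u_2/u_1,\dots,u_m/u_1)$. The $u_i$ form a separating transcendence basis, so $K/k_1$ is separable of transcendence degree one. The order of vanishing at $s$ is a valuation of $K$, trivial on $k_1$, with residue field $\kappa(s)\otimes_{k_0}k_1$. The algebraic closure of $k_1$ in $K$ embeds in this residue field. Hence it is generated over $k_1$ by elements algebraic over $k_0$, and so equals $k_1$. Take $k=k_0$ in characteristic zero and $k=k_0(u_2/u_1)$ otherwise.
\end{proof}

Spreading out, we obtain a smooth morphism of affine schemes $\cX=\Spec R\to\mathcal S$ that induces $K/k_1$ and whose fibers are geometrically integral curves. Here $\mathcal S$ is open in an affine space over the ring $\cO$ of $S_0$-integers of $k$, for some finite set of places $S_0$. We may assume that $n\in\cO^\times$, that $A$ extends to an Azumaya algebra $\cA$, and that $\beta$ extends to $H^2(\cX)$. The class group of a normal domain finitely generated over $\Z$ is finitely generated (see \cite{Kahn}). So, after shrinking $\cX$ and $\mathcal S$, we may also assume that $\Pic(R)=0$. We are then in the situation of \S\ref{S:Curves}.

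Let $X/k_1$ be the generic fiber. Choose $z_1,\dots,z_N\in\cA$ that span $\cA|_Q$ over $\bar k_1$ for every finite subscheme $Q\subset X_{\bar k_1}$ of length $\leqslant10$. For example, multiply module generators of $\cA$ by all monomials of degree $\leqslant9$ in ring generators of $R$. Put $E=k_1(t_1,\dots,t_N)$ and $z_t=\sum t_iz_i$, and let $C\subset X_E$ be the zero scheme of $\Nrd(z_t)$.

\begin{lemma}\label{L:Point}
We have $C=\Spec P$, where $P/E$ is a separable field extension of degree $d\geqslant5$. The absolute Galois group of $\bar k_1E$ is $3$-transitive on the geometric points of $C$. The field $P$ contains $K$, and the kernel of $\Br(K)\to\Br(P)$ is $\langle[A]\rangle$.
\end{lemma}

\begin{proof}
For $m\leqslant5$, let $I_m\subset X^m\times\A^N$ be the scheme of tuples $(x_1,\dots,x_m,t)$ with the $x_i$ distinct and $\Nrd(z_t(x_i))=0$ for all $i$. Over the space of distinct $m$-tuples, $t\mapsto(z_t(x_i))_i$ is a surjection of vector bundles. Since the hypersurface $\det=0$ is geometrically integral, $I_m$ is geometrically integral of dimension $N$. We can also prescribe $z_t$ to first order at $m$ given geometric points, so that $\Nrd(z_t)$ has a simple zero at each. Hence $I_m\to\A^N$ is \'etale at some point. Its generic fiber is therefore nonempty, finite \'etale, and connected over $\bar k_1E$. The cases $m=1,5,3$ give the first two assertions.

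The field $P$ is the function field of $I_1$. So it is purely transcendental over $K(H)$, where $H$ is the $K$-variety of elements of $A$ of reduced rank $n-1$. This variety is smooth and geometrically integral, and it has a point over a field $L\supset K$ if and only if $L$ splits $A$. In particular, $P$ splits $A$. Moreover, $\Br(L)\to\Br(L(H))$ is injective for every splitting field $L$ of $A$. So a class split by $P$ is split by all such $L$, and Amitsur's theorem applies.
\end{proof}

Our task is thus to show that $\beta|_C=0$. Let $B$ be a dense affine open subscheme of $\A^N_{\mathcal S}$ over which the zero scheme of $\Nrd(z_t)$ is finite \'etale. Note that $B$ is open in an affine space $\A^q_\cO$ and has function field $E$. For a $B$-scheme $T$, put $X_T=\cX\times_{\mathcal S}T$, and let $C_T\subset X_T$ be that zero scheme.

By Deligne's generic base change theorem \cite[Th.\ finitude, 1.9]{Del}, we can shrink $B$ so that the higher direct images of $\mu_n$ and $j_!\mu_n$ under $p\colon X_B\to B$ are finite locally constant and commute with base change. Here $j$ is the inclusion of $X_B\setminus C_B$. Put $M=R^1p_*j_!\mu_n$ and $M_0=R^1p_*\mu_n$. The geometric fibers are connected affine curves. So $p_*\mu_n=\mu_n$, $p_*j_!\mu_n=0$, and the direct images in degrees $\geqslant2$ vanish. The Leray spectral sequence gives, functorially in $T$, an identification
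\begin{equation}\label{E:rel}
H^2(X_T,C_T)=H^1(T,M)
\end{equation}
and an exact sequence
\begin{equation}\label{E:abs}
H^0(T,M_0)\xrightarrow{\ d_2\ }H^2(T)\longrightarrow H^2(X_T)\longrightarrow H^1(T,M_0).
\end{equation}
Since $\alpha|_C=0$, we may assume that $\alpha$ lifts to a class $\alpha'\in H^2(X_B,C_B)$. After shrinking $B$ again, there is a connected finite \'etale Galois cover $B'\to B$, with group $G$, such that:

\begin{itemize}
\item[(B1)] $M$ and $\mu_n$ are constant on $B'$, and so is $\mu_4$ if $n$ is even. The scheme $C_{B'}$ is a disjoint union of sections $s_1,\dots,s_d$.
\item[(B2)] $\alpha'$ vanishes in $H^2(X_{B'},C_{B'})$, and $\beta$ vanishes in $H^2(X_{B'})$.
\item[(B3)] For every point of $B'$ with values in a finite field $\kappa$, there is a rational function $h$ on $X_\kappa$ with order $1$ at $s_1$, order $-1$ at $s_2$, and order divisible by $n$ elsewhere, which is an $n$th power in the completions at $s_3,\dots,s_d$ and at all places at infinity.
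\end{itemize}

Indeed, (B1) and (B2) hold over a separable closure of $E$, and they spread out. For (B3), work first on the smooth completion of $X_{\bar E}$. As its Jacobian is divisible, there is a function $h$ with divisor $s_1-s_2+n\mathfrak d$, where $\mathfrak d$ avoids the $s_j$ and the points at infinity. The completion, all these points, $\mathfrak d$, $h$, and $n$th roots of the values of $h$ at $s_3,\dots,s_d$ and at infinity are defined over a finite normal extension of $E$. After shrinking $B$, they spread out over a finite cover that is radicial over an \'etale Galois cover $B'$. Points with values in a finite field lift along a radicial cover, and Hensel's lemma gives (B3).

Call a $k$-rational point $b$ of $B_k$ \emph{inert} if the fiber of $B'$ over $b$ is the spectrum of a field $\Omega$. In that case $\Gal(\Omega/k)=G$.

\begin{prop}\label{P:Fiber}
If $b$ is inert, then $\beta|_{X_b}$ lifts to a class in $H^2(X_b,C_b)$ that vanishes over $\Omega$.
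\end{prop}

\begin{proof}
We have $C_b=\Spec F$ for a field $F$, and the sections $s_j$ give the embeddings $\iota_j\colon F\to\Omega$. By Lemma \ref{L:Point} and (B1), the fields $F$ and $\Omega$ are as in \S\ref{S:Char}. For every sufficiently large finite set of places $S$, the point $b$ extends to $T=\Spec\cO_{k,S}$. Then $X_T$ and $C_T=\Spec\cO_{F,S}$ are closed subschemes of the affine open subscheme $\cX\times_\cO T$ of $\cX$. We will apply \S\ref{S:Curves} to this open subscheme.

As $\alpha|_{C_T}=0$, we can use Lemma \ref{L:Lift}(i) with $W=C_T$ and a polynomial having $n$ distinct roots in $\cO_{F,S}$. This shows that $\beta|_{C_b}=0$. So $\beta|_{X_b}$ lifts to some $\beta'\in H^2(X_b,C_b)$. By (B2), we have $\beta'_\Omega=\partial(y_1,\dots,y_d)$ for some $y_j\in\Omega^\times$, where
$$\partial\colon H^1(C_\Omega)=(\Omega^\times/\Omega^{\times n})^d\longrightarrow H^2(X_\Omega,C_\Omega)=H^1(\Omega,M)$$
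is the boundary map. Up to sign, $\partial$ is induced by the geometric boundary map $\mu_n^d\to M$, whose kernel is the diagonal. Both modules are constant over $\Omega$, so the kernel of $\partial$ is also the diagonal. Since $\beta'_\Omega$ is $G$-invariant, it follows that
\begin{equation}\label{E:equiv}
\sigma(y_1/y_2)\equiv y_{\sigma(1)}/y_{\sigma(2)}\pmod{\Omega^{\times n}}\quad\text{for all }\sigma\in G.
\end{equation}
Put $y=y_1/y_2$. Suppose that $y\equiv\iota_1(u)/\iota_2(u)\pmod{\Omega^{\times n}}$ for some $u\in F^\times$. Subtracting the boundary of $u$ from $\beta'$, we may assume that $y$ is an $n$th power. By (\ref{E:equiv}) and $2$-transitivity, all the $y_j$ are then congruent. So $\beta'_\Omega=0$, and we are done.

It remains to derive a contradiction if there is no such $u$. Enlarge $S$ so that it is as in \S\ref{S:Char}, the $y_j$ are $S$-units, $\beta'$ extends to a lift of $\beta$ in $H^2(X_T,C_T)$, and the relation $\beta'=\partial(y_1,\dots,y_d)$ holds over $T\times_BB'=\Spec\cO_{\Omega,S}$. Apply Proposition \ref{P:Char} to $y$. Let $v_i\in T$ be the point below $\fP_i$. Since $\kappa(v_i)=\kappa(\fP_i)$, the prime $\fP_i$ lifts $v_i$ to a point of $B'$. Put
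$$W_1=C_T,\qquad W_2=\coprod_iX_{v_i},\qquad Z=W_1\cap W_2=\coprod_iC_{v_i},\qquad W=W_1\cup W_2.$$
Each $C_{v_i}$ consists of the $d$ reduced rational points $s_j(\fP_i)$. In
$$H^2(W,W_1)=\bigoplus_iH^2(X_{v_i},C_{v_i}),$$
the class $\alpha'$ restricts to zero by (B2). The class $\beta'$ restricts to the boundary of the function $g\in\cO(Z)^\times$ with value $y_j\bmod\fP_i$ at $s_j(\fP_i)$. Hence $\alpha|_W=0$ and $\beta|_W=\partial_W(g)$.

Define $\rho_s$ to be $(\,\cdot\,|\fP_i)$ at $s_1(\fP_i)$, its negative at $s_2(\fP_i)$, and zero at the other points of $Z$. By Proposition \ref{P:Char}(a),(b), $\rho$ is admissible for $W_1$. It is also admissible for $W_2$: on $X_{v_i}$, take the Kummer character of $h^{-1}$, with $h$ as in (B3), and use the tame symbol formula (\ref{E:tame}). Now Proposition \ref{P:Rec} gives $\sum_i(y|\fP_i)=0$, contradicting Proposition \ref{P:Char}(c).
\end{proof}

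To return to the generic fiber, we need a specialization lemma. Its proof combines the usual derivation of Hilbert irreducibility from Chebotarev's theorem with an argument of Harari \cite[Th\'eor\`eme 2.1.1]{Har}.

\begin{lemma}\label{L:Spec}
Let $\delta_1,\dots,\delta_m\in H^2(X_B)$ have nonzero images in $H^2(X_E)$. Then there is an inert point $b$ such that $\delta_i|_{X_b}\neq0$ for all $i$.
\end{lemma}

\begin{proof}
We use the following form of Chebotarev's theorem. Let $Y$ be a regular integral scheme, dominant and of finite type over $\cO$, with a connected finite \'etale Galois cover. Then for each conjugacy class of the Galois group, there are infinitely many $v\in\Spec\cO$ such that the fiber $Y_v$ has a $\kappa(v)$-point with Frobenius in this class. Indeed, the closed points of $Y$ with this Frobenius have positive Dirichlet density \cite{Serre}. The points in any one fiber have density zero. So do the points of degree $\geqslant2$ in their fibers, because $\sum_v\sum_{i\geqslant2}|\kappa(v)|^{-i}$ converges.

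Enlarge $B'$ so that $M_0$ is constant on it and the images $\bar\delta_i\in H^1(B,M_0)$ vanish on it. This only shrinks the set of inert points. Let $b$ be inert. Inflation is injective on $H^1$, so a nonzero $\bar\delta_i$ remains nonzero at $b$. If $\bar\delta_i=0$, then $\delta_i$ comes from some $\gamma_i\in H^2(B)$ by (\ref{E:abs}). We have $H^0(b,M_0)=H^0(B,M_0)$. So $\delta_i|_{X_b}=0$ only if one of the classes $\gamma_i-d_2(\xi)$, with $\xi\in H^0(B,M_0)$, vanishes at $b$. These classes form a finite set $\Gamma\subset H^2(B)$, and each is nonzero in $\Br(E)$ because it maps to some $\delta_i$. It suffices to find an inert $b$ at which no $\gamma\in\Gamma$ vanishes.

If $\gamma_E$ comes from $\Br(k)$, then $\gamma(b)\neq0$ for all $b$. Otherwise, since ${}_n\Br(\A_k^q)={}_n\Br(k)$, the class $\gamma$ has a nonzero residue $\psi$ along an irreducible hypersurface of $\A^q_k$. Choose an open $U\subset\A^q_\cO$ that meets the closure of this hypersurface in a nonempty regular divisor $Y=\{\eta=0\}$, such that $U\setminus Y\subset B$ and $\psi\in H^1(Y,\Z/n\Z)$. For infinitely many $v$, there is a $\kappa(v)$-point $s$ of $Y_v$ with $\psi(s)\ne0$. As $\eta\notin\fm_s^2$, we can lift $s$ to a $v$-adic integral point $b_v$ of $U$ with $v(\eta(b_v))=1$. For every $b$ sufficiently close to $b_v$, the residue of $\gamma(b)$ at $v$ is $\psi(s)$, by functoriality of residues \cite[\S3.7]{CTS}. Thus $\gamma(b)\neq0$.

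Impose one such local condition for each nonconstant $\gamma\in\Gamma$. In addition, for each conjugacy class of $G$, require $b$ to reduce to a $\kappa(v)$-point of $B_v$ with Frobenius in that class. All these conditions can be placed at distinct $v$, so weak approximation in $\A^q_k$ provides a point $b$ satisfying them. The image in $G$ of the absolute Galois group of $k$ then meets every conjugacy class. So it equals $G$, and $b$ is inert.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:Main}.} By inflation and (\ref{E:rel}), each element $\xi$ of the finite group $H^1(G,M(B'))$ gives a class in $H^2(X_B,C_B)$. Let $\theta_\xi$ be its image in $H^2(X_B)$; it vanishes on $C_B$. If $b$ is inert, every class in $H^2(X_b,C_b)=H^1(k,M)$ that vanishes over $\Omega$ is inflated from some $\xi$. So, by Proposition \ref{P:Fiber}, for each inert $b$ one of the finitely many classes $\beta-\theta_\xi$ vanishes on $X_b$. By Lemma \ref{L:Spec}, one of them vanishes on $X_E$. Hence $\beta|_C=0$, and $\beta\in\langle[A]\rangle$ by Lemma \ref{L:Point}. \hfill$\Box$

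\begin{thm}\label{T:Genus}
Let $K$ be as in Theorem \ref{T:Main}, and let $D$ be a central division $K$-algebra of exponent $e$ prime to $\chr K$. Then
$$\gen(D)=\{\,m[D] \mid \gcd(m,e)=1\,\},\quad\text{and so}\quad |\gen(D)|=\varphi(e).$$
\end{thm}

\begin{proof}
The degree and the exponent of $D$ have the same prime factors, so Theorem \ref{T:Main} applies. If $[D']\in\gen(D)$, then each of $D$ and $D'$ is split by all maximal subfields of the other. Hence $\langle[D']\rangle=\langle[D]\rangle$. Conversely, division algebras that generate the same subgroup have the same splitting fields. So they have the same degree and the same maximal subfields.
\end{proof}

\begin{cor}\label{C:Two}
Over any finitely generated field of characteristic $\neq2$, every central division algebra $D$ of exponent $2$ satisfies $|\gen(D)|=1$.
\end{cor}

\begin{proof}
There is no such algebra over a finite field. Over a global field, the assertion follows from the Albert--Brauer--Hasse--Noether theorem \cite[3.6]{CRR13}. Theorem \ref{T:Genus} covers all other fields.
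\end{proof}

\section{Generalizations}\label{S:Gen}

The genus of an absolutely almost simple simply connected $K$-group is the set of isomorphism classes of its $K$-forms that have the same isomorphism classes of maximal $K$-tori. For inner forms of type $\mathsf A_{n-1}$ over a finitely generated field of characteristic prime to $n$, it is finite by \cite[Theorem 5.3]{CRR13}. Since Theorem \ref{T:Main} involves only generic subfields, we can compute it.

\begin{thm}\label{T:Groups}
Let $K$ and $A$ be as in Theorem \ref{T:Main}, with $A$ of degree $n\geqslant2$ and exponent $e$. The genus of $\mathrm{SL}_{1,A}$ consists of the groups $\mathrm{SL}_{1,A'}$ with $\deg A'=n$ and $\langle[A']\rangle=\langle[A]\rangle$. It has one element if $e\leqslant2$, and $\varphi(e)/2$ elements otherwise.
\end{thm}

\begin{proof}
We use two facts established in the proof of \cite[Theorem 5.3]{CRR13}. First, every group in the genus is an inner form, so it is $\mathrm{SL}_{1,A'}$ for some $A'$ of degree $n$. Second, if the norm one torus of a generic maximal subfield $L\subset A$ is isomorphic to a maximal torus of $\mathrm{SL}_{1,A'}$, then $L$ embeds in $A'$. Theorem \ref{T:Main} now gives $[A']\in\langle[A]\rangle$, and by symmetry the two classes generate the same subgroup.

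Conversely, an \'etale algebra of degree $n$ embeds in $A$ if and only if each of its field factors splits $A$. So algebras of degree $n$ that generate the same subgroup have the same maximal \'etale subalgebras, and their norm one groups have the same maximal tori. The count follows because $\mathrm{SL}_{1,A'}\simeq\mathrm{SL}_{1,A''}$ exactly when $[A']=\pm[A'']$.
\end{proof}

In particular, when the base field in \cite[Theorem 1.5]{CRR24} is infinite, a single variable can replace the $n-1$ variables adjoined there.

\begin{rem}\label{R:p}
We do not know whether Theorem \ref{T:Main} holds when $p=\chr K$ divides $n$, although the genus is still finite in that case \cite{CRR20}. Our proof does not extend as it stands. For instance, it detects $\beta$ by characters of the groups $\kappa(s)^\times$, and these groups have order prime to $p$.
\end{rem}

\end{document}
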